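# Lipschitz extension from $n$ points: beyond $\sqrt{\log n}$ for Banach targets, and the sharp bound for Hilbert targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{ae}(n)$ be the worst loss in the Lipschitz constant when a Banach-space-valued map is extended from an $n$-point subset of a metric space. We prove that $\mathrm{ae}(n)\ge(\log n)^{4/7-o(1)}$. This passes the exponent $1/2$ obtained by Johnson and Lindenstrauss in 1984, and shows that the metric analogue of the Kadec–Snobar theorem is false. We also prove that for Hilbert targets the worst loss has order exactly $\sqrt{\log n/\log\log n}$.

## 1. Introduction

Farmer and Johnson [FJ] introduced Lipschitz $p$-summing maps in order to carry the theory of summing operators over to metric spaces. They showed that the Lipschitz and linear notions agree for linear maps, and Fernández-Unzueta [F] proved the multilinear counterpart. Both proofs combine differentiation with a Lipschitz extension into $\ell_\infty^m$.

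The extension step is where the linear theory is hardest to transfer. Linear $2$-summing operators extend to every superspace, and the identity of a $k$-dimensional space has $2$-summing norm $\sqrt k$. This gives the Kadec–Snobar theorem: an operator on a $k$-dimensional subspace extends with loss at most $\sqrt k$. Pellegrino and Teixeira [PT] recently showed that Lipschitz $2$-summing maps need not extend, so this proof has no metric version. Whether its *conclusion* survives, with $\log n$ in its usual role as the dimension of an $n$-point space, is a much older question.

Let $\mathrm{ae}(n)$ be the infimum of all $K$ with the following property. For every metric space $M$, every $X\subset M$ with $|X|\le n$, and every real Banach space $Z$, each $1$-Lipschitz map $X\to Z$ has a $K$-Lipschitz extension $M\to Z$. Define $\mathrm{ae}_H(n)$ in the same way, with $Z$ a Hilbert space. To my knowledge, the best previous bounds are
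$$
\sqrt{\log n}\lesssim \mathrm{ae}(n)\lesssim\frac{\log n}{\log\log n},
\qquad
\sqrt{\frac{\log n}{\log\log n}}\lesssim \mathrm{ae}_H(n)\lesssim\sqrt{\log n}.
$$
Both bounds on $\mathrm{ae}_H$ are due to Johnson and Lindenstrauss [JL]. The upper bound on $\mathrm{ae}$ is due to Lee and Naor [LN], improving [JLS]. The lower bound is due to Naor and Rabani [NR]. They call the determination of $\mathrm{ae}(n)$ a major open problem, and note that the Kadec–Snobar theorem prevents the linearization method from going beyond $\sqrt{\log n}$.

**Theorem 1.** There is $c>0$ such that, for all large $n$,
$$
\mathrm{ae}(n)\ge c\,\frac{(\log n)^{4/7}}{(\log\log n)^{18/7}} .
$$

**Theorem 2.** For all large $n$,
$$
\mathrm{ae}_H(n)\asymp\sqrt{\frac{\log n}{\log\log n}} .
$$

The new part of Theorem 2 is the upper bound. Theorem 1 does not determine $\mathrm{ae}(n)$: the exponent now lies between $4/7$ and $1$. An $n$-point space has doubling constant at most $n$. Hence Theorem 1 also shows that the $O(\log\lambda)$ extension bound of [LN] for $\lambda$-doubling subsets cannot be improved to $O((\log\lambda)^\theta)$ for any $\theta<4/7$.

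A lower bound with exponent $2/3$ is known for the related $0$-extension problem [ST]. It concerns maps into $X$ itself and does not bound $\mathrm{ae}(n)$, since a Banach-valued extension may use arbitrary signed combinations of the given values.

**Idea of Theorem 1.** Our space is a lamplighter-type space over a graph of large girth whose edges have length $\ell$. There are $m$ lamps. Each has a *depth*, which performs a random walk as one moves in the graph, and a lamp can be switched only at depth $1$.

An extension with constant $K$ produces a smoothing operator. This operator must randomize the lamps at depth $1$. Unless $K^2\gtrsim m\ell$, it cannot randomize those at depth about $\sqrt m$. Heuristically, then, there is a transition at some depth $j$. One step in the graph moves about $m/j$ lamps across the transition. Correcting them costs $m/j$ switches and, in the critical range, a trip of about $j^2$ edges. This suggests
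$$K\ell\gtrsim\min_j\,(m/j+\ell j^2),\qquad\text{that is,}\qquad K\gtrsim (m/\ell)^{2/3}.$$
The two alternatives balance at $\ell=m^{1/7}$.

**Credits.** Attaching the set $X$ by pendant edges follows [CKR, NR]. The comparison of two averaged traces in Section 6 is in the spirit of Enflo [E]. The proof of Theorem 2 uses Gaussian processes, in the spirit of Marcus and Pisier [MP]. It also uses a free-energy derivative of the kind familiar from the I-MMSE formula [GSV], and averaging over $\log\log n$ scales as in [LN].

**Tools.** We use the theorems of Hahn–Banach, McShane and Birkhoff, Hoeffding's inequality, and the following two results.

* (Erdős–Sachs [ES].) For all integers $D,\gamma\ge3$ there is a $D$-regular graph with girth at least $\gamma$ and at most $4D^{\gamma}$ vertices.
* (Carne–Varopoulos [C].) If a Markov kernel $P$ is reversible with respect to $\pi$, then
$$P^t(x,y)\le2\sqrt{\pi_y/\pi_x}\;e^{-\mathrm{dist}(x,y)^2/(2t)},$$
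where $\mathrm{dist}$ is the distance in the transition graph.

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line. The notation $\mathbb E_y$ means the uniform average over a finite set.

## 2. From extensions to a smoothing operator

**Lemma 3.** Let $(G,d)$ be a finite metric space and let $K>\mathrm{ae}(|G|)$. There is a linear map $T:\mathbb R^G\to\mathbb R^G$ such that, for all $f$,
$$
\mathrm{Lip}(Tf)\le K\,\mathrm{Lip}(f),\tag{T1}
$$
$$
\mathrm{Lip}(Tf)\le \tfrac12\|f\|_\infty,\tag{T2}
$$
$$
\|Tf-f\|_\infty\le 2K^2\,\mathrm{Lip}(f).\tag{T3}
$$

*Proof.* Attach to each $v\in G$ a new point $v^*$ by a pendant edge of length $2K$. Let $X=\{v^*:v\in G\}$ and $M=G\cup X$. Thus $d(v^*,w)=d(v,w)+2K$, and $d(v^*,w^*)=d(v,w)+4K$ for $v\neq w$.

Fix $x_0\in X$. Let $Z$ be the dual of the space of Lipschitz functions on $X$ that vanish at $x_0$. The evaluation map $X\to Z$ is $1$-Lipschitz, so it has a $K$-Lipschitz extension $\Phi:M\to Z$.

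Given $f\in\mathbb R^G$, put $f^*(v^*)=f(v)$. Then
$$\mathrm{Lip}(f^*)\le\min\{\mathrm{Lip}(f),\ \|f\|_\infty/(2K)\}.$$
The function $f^*(x_0)+\langle\Phi(\cdot),f^*-f^*(x_0)\rangle$ extends $f^*$ to $M$, depends linearly on $f$, and is $K\,\mathrm{Lip}(f^*)$-Lipschitz. Let $Tf$ be its restriction to $G$. Then (T1) and (T2) are immediate, and (T3) follows from $d(v,v^*)=2K$. ∎

## 3. The construction

Let $J$ be a sufficiently large integer, and set
$$
m=J^2,\quad \Lambda=\log m,\quad D=m^8,\quad g=\Big\lfloor \frac{m}{4\Lambda^2}\Big\rfloor,\quad \ell=m^{1/7},\quad R=g\ell .
$$
Note that $R\ge m$. Let $\Omega=\{-1,1\}^m$, a group under coordinatewise multiplication with identity $\mathbf 1$.

### 3.1. The depth chain

For $1\le j\le J$ put $w_j=\lceil J/j\rceil$. Let $W=\sum_j w_j$ and $\pi_j=w_j/W$. Then $W\le CJ\Lambda$, so $\pi_j\ge c/(j\Lambda)$. Define a Markov kernel on $\{1,\dots,J\}$ by
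$$
P(j+1,j)=\frac12,\qquad P(j,j+1)=\frac{w_{j+1}}{2w_j}\qquad(1\le j<J),
$$
with the remaining mass on the diagonal. It is reversible with respect to $\pi$.

Let $a$ and $b$ be the indicator functions of $\{1\}$ and of $\{j>J/2\}$, each normalized to have $\pi$-mean $1$. Then $0\le a,b\le C\Lambda$. Define $u$ by $u(1)=0$ and
$$
u(j+1)-u(j)=\frac{2}{\pi_{j+1}}\sum_{k\le j}\pi_k\big(a(k)-b(k)\big).
$$
The partial sums here lie in $[0,1]$, and the full sum is $0$. Since $\pi_jP(j,j+1)=\pi_{j+1}/2$, we obtain
$$
Pu-u=a-b,\qquad |u(j')-u(j)|\le C\Lambda j\quad\text{whenever }|j'-j|\le1.\tag{1}
$$

### 3.2. A random labelled graph

Let $\Sigma$ be a set with $w_j$ elements of depth $j$, for each $j$. For $s,s'\in\Sigma$ of depths $j,j'$, put $Q(s,s')=P(j,j')/w_{j'}$. This matrix is symmetric and stochastic. By Birkhoff's theorem there is a random permutation $\sigma$ of $\Sigma$ with $\Pr(\sigma s=s')=Q(s,s')$. By symmetry, $\sigma^{-1}$ has the same property.

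Let $\Gamma$ be a $D$-regular graph with girth at least $2g+4$ and at most $4D^{2g+4}$ vertices. Orient its edges arbitrarily. For every edge $e$ and every $i\le m$, take an independent copy $\sigma_{e,i}$ of $\sigma$. Define a graph $Y$ on $V(\Gamma)\times\Sigma^m$ as follows: for each edge $e$ from $p$ to $p'$, join
$$
\big(p,(s_i)_i\big)\quad\text{to}\quad\big(p',(\sigma_{e,i}s_i)_i\big).
$$
Then $Y$ covers $\Gamma$, so it is $D$-regular and has girth at least $2g+4$. In particular, every ball of radius $g+1$ induces a tree. Write $d_Y$ for the graph distance, which may be infinite.

For $y=(p,(s_i)_i)$, let $\lambda_i(y)$ be the depth of $s_i$. The labels have three properties.

* They change by at most $1$ along an edge.
* For uniform $y\in Y$, each $\lambda_i(y)$ has law $\pi$.
* Fix $y$, and identify its ball of radius $g$ with the corresponding ball in $\Gamma$. With respect to the random permutations, $\lambda_1,\dots,\lambda_m$ are independent Markov chains indexed by this rooted tree, each with kernel $P$.

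For $y\in Y$, $y'\sim y$ and $z\in\Omega$, define
$$
A_y(z)=\frac1m\sum_i a(\lambda_i(y))z_i,\qquad
B_y(z)=\frac1m\sum_i b(\lambda_i(y))z_i,
$$
$$
U_{yy'}(z)=\frac1m\sum_i\big(u(\lambda_i(y'))-u(\lambda_i(y))\big)z_i .
$$
Let $h_{yy'}=\max\{-\Lambda^2,\min\{U_{yy'},\Lambda^2\}\}$. Then
$$
h_{y'y}=-h_{yy'},\qquad \|A_y\|_\infty,\|B_y\|_\infty\le C\Lambda,\qquad \mathbb E_yA_y(\mathbf 1)=\mathbb E_yB_y(\mathbf 1)=1.\tag{2}
$$

Call $y$ *good* if the following two conditions hold.

**(G1)** $\ \big\|\frac1D\sum_{y'\sim y}h_{yy'}-(A_y-B_y)\big\|_\infty\le m^{-3}$.

**(G2)** For every $1\le\tau\le g$ and every walk $y=y_0,y_1,\dots,y_\tau$, the set $I=\{i:\lambda_i(y_t)=1\text{ for some }t\}$ satisfies
$$
\sum_{i\in I:\ \lambda_i(y)>\Lambda\sqrt\tau}\lambda_i(y)^2\le\Lambda^2\tau^2 .
$$

**Lemma 4.** The permutations can be chosen so that all but a fraction $m^{-3}$ of the vertices are good.

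*Proof.* It suffices to show that a fixed $y$ fails each condition with probability at most $m^{-4}$.

For (G1), fix $z$. The $D$ variables $U_{yy'}(z)$ are independent and identically distributed. By (1), their mean is $A_y(z)-B_y(z)=O(\Lambda)$. Each is a sum of $m$ independent terms bounded by $CJ\Lambda/m$. Since $J^2=m$, Hoeffding's inequality gives
$$\Pr(|U_{yy'}(z)|>\Lambda^2)\le2e^{-c\Lambda^2}.$$
As $|U_{yy'}|\le CJ\Lambda$, truncation changes the mean by at most $CJ\Lambda e^{-c\Lambda^2}\le m^{-3}/2$.

By Hoeffding's inequality again, $\frac1D\sum_{y'}h_{yy'}(z)$ differs from its mean by more than $m^{-3}/2$ with probability at most $2\exp(-m^2/(8\Lambda^4))$. A union bound over the $2^m$ values of $z$ gives the required estimate.

For (G2), fix $\tau$ and a walk, specified by its projection to $\Gamma$. The events $\{i\in I\}$ are independent. If $j=\lambda_i(y)>\Lambda\sqrt\tau$, the Carne–Varopoulos bound gives
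$$
\Pr(i\in I)\le2\tau\sqrt J\,e^{-j^2/(4\tau)}\le m^{-1}e^{-j^2/(8\tau)} .
$$
So if $V$ denotes the sum in (G2), then $\mathbb E e^{V/(8\tau)}\le(1+1/m)^m\le e$. Hence
$$\Pr(V>\Lambda^2\tau^2)\le e^{1-\Lambda^2\tau/8}.$$
There are $D^\tau=e^{8\Lambda\tau}$ walks of length $\tau$, and $\sum_{\tau\ge1}e^{1+8\Lambda\tau-\Lambda^2\tau/8}\le m^{-4}$ for large $m$. ∎

Fix such a choice from now on.

### 3.3. The metric space

Let $G=Y\times\Omega$, with two kinds of edges.

* A *move* joins $(y,z)$ to $(y',z)$ when $y\sim y'$. It has length $\ell$.
* A *switch* joins $(y,z)$ to $(y,z')$ when $z,z'$ differ only in a coordinate $i$ with $\lambda_i(y)=1$. It has length $1$.

Let $d$ be the minimum of $R$ and the shortest-path distance. Distinct points are at distance at least $1$, and $\Omega$ acts on $G$ by isometries. Points over $y$ and $x$ are at distance at least $\min\{R,\ell\, d_Y(y,x)\}$. Finally,
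$$
\log|G|\le Cm\Lambda.\tag{3}
$$

## 4. Estimates on a fibre

For $h:\Omega\to\mathbb R$ and $y\in Y$, put
$$
\|h\|_y=\max\Big\{\frac{\|h\|_\infty}{R},\ \max_{z\ne z'}\frac{|h(z)-h(z')|}{d((y,z),(y,z'))}\Big\}.
$$
This norm is invariant under translations of $\Omega$, and $\|h\|_y\le2\|h\|_\infty$.

**Lemma 5.** If $y$ is good and $y'\sim y$, then
$$
\|B_y\|_y\le \frac{C\Lambda^3}{m\ell},\qquad \|h_{yy'}\|_y\le\frac{C\Lambda^2}{(m^2\ell)^{1/3}} .
$$

*Proof.* Put $\rho_*=(m^2\ell)^{1/3}$, so that $\ell\le\rho_*\le m\le R$. Also $1/R\le C\Lambda^2/(m\ell)$. These inequalities handle the sup-norm terms and the pairs at distance $R$.

Suppose now that $1\le\rho=d((y,z),(y,z'))<R$, and let $\Delta=\{i:z_i\ne z_i'\}$. A shortest path projects to a walk from $y$ with $\tau_0\le\rho/\ell<g$ steps. Every $i\in\Delta$ is switched along the path. Therefore $|\Delta|\le\rho$, and each $i\in\Delta$ has depth $1$ somewhere on the walk.

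If $\tau_0=0$, add an arbitrary step to the walk. In either case we may apply (G2) with $\tau=\max\{\tau_0,1\}\le\rho$ and $\Delta\subset I$.

Consider $B_y$ first. If $\tau_0=0$, then $B_y(z)=B_y(z')$. Otherwise, since $\Lambda\sqrt\tau\le\Lambda\sqrt g\le J/2$, condition (G2) gives
$$
\#\{i\in\Delta:\lambda_i(y)>J/2\}\le 4\Lambda^2\tau^2/m\le\tau\le\rho/\ell .
$$
Hence $|B_y(z)-B_y(z')|\le C\Lambda\rho/(m\ell)$.

For $h_{yy'}$, split $\Delta$ at depth $\Lambda\sqrt\tau$. By (G2),
$$
\sum_{i\in\Delta}\lambda_i(y)\le|\Delta|\Lambda\sqrt\tau+\frac{\Lambda^2\tau^2}{\Lambda\sqrt\tau}\le2\Lambda\sqrt\tau\,\rho .
$$
By (1) and the truncation,
$$
\frac{|h_{yy'}(z)-h_{yy'}(z')|}{\rho}\le C\Lambda^2\min\Big\{\frac{\sqrt\tau}{m},\frac1\rho\Big\}.
$$
If $\rho\ge\rho_*$, the second entry is at most $1/\rho_*$. If $\rho<\rho_*$, then $\tau\le\rho_*/\ell$, so the first entry is at most $\sqrt{\rho_*/\ell}\,/m=1/\rho_*$. ∎

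## 5. Localizing the operator to a fibre

Suppose that $\mathrm{ae}(|G|)<K\le m$, and let $T$ be given by Lemma 3. Let $\mathcal L_y$ be the space of functions on $G$ that vanish over all $x\in Y$ with $d_Y(x,y)>g$. The Lipschitz constant is a norm on $\mathcal L_y$. Put
$$
\varepsilon(y,\omega)=\max\{|Tf(y,\omega)|:\ f\in\mathcal L_y,\ f(y,\cdot)=0,\ \mathrm{Lip}(f)\le1\}.
$$
By (T3), $\varepsilon(y,\omega)\le2K^2$. The branching of $Y$ gives a much better bound on average.

**Lemma 6.** For every $\omega\in\Omega$, we have $\mathbb E_y\,\varepsilon(y,\omega)\le4K\ell$.

*Proof.* For $y'\sim y$ and $r\in\{g,g+1\}$, let the *branch* $\mathrm{Br}_r(y,y')$ be the set of endpoints of non-backtracking walks from $y$ that have first step $y'$ and length between $1$ and $r$. For fixed $y$ and $r$, these sets are disjoint and do not contain $y$.

Let $N_r(y,y')$ be the maximum of $Tf(y,\omega)$ over all $1$-Lipschitz $f:G\to\mathbb R$ supported on $\mathrm{Br}_r(y,y')\times\Omega$. Let $\overline N_r$ be its average over directed edges.

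A sum of disjointly supported $1$-Lipschitz functions is $2$-Lipschitz, because at most two summands matter for a given pair of points. Applying (T3) to a sum of maximizers gives $\sum_{y'\sim y}N_{g+1}(y,y')\le4K^2$. Hence $\overline N_{g+1}\le4K^2/D$.

Next fix $y\sim y'$. Let $f$ be the sum of maximizers for $N_g(y',y'')$ over the neighbours $y''\ne y$ of $y'$. Then $f$ is $2$-Lipschitz and is supported over $\mathrm{Br}_{g+1}(y,y')$. By (T1),
$$
\sum_{y''\sim y',\,y''\ne y}N_g(y',y'')=Tf(y',\omega)\le Tf(y,\omega)+2K\ell\le2N_{g+1}(y,y')+2K\ell .
$$
Averaging over directed edges gives $(D-1)\overline N_g\le8K^2/D+2K\ell\le3K\ell$. So $D\overline N_g\le4K\ell$.

It remains to show that $\varepsilon(y,\omega)\le\sum_{y'\sim y}N_g(y,y')$. Let $f$ be admissible in the definition of $\varepsilon(y,\omega)$. It is the sum of the functions $f\cdot 1_{\mathrm{Br}_g(y,y')\times\Omega}$, so it suffices to check that each of these is $1$-Lipschitz.

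Take $v$ over the branch and $v'$ not over it. Any path from $v$ to $v'$ leaves the branch either over $y$ or over a vertex at distance $g+1$ from $y$, and $f$ vanishes there. So $|f(v)|$ is at most the length of the path. Also $|f(v)|\le R$, since $f$ has a zero. Thus $|f(v)|\le d(v,v')$, as required. ∎

Write $\varepsilon_y=\mathbb E_\omega\,\varepsilon(y,\omega)$, so that $\mathbb E_y\varepsilon_y\le4K\ell$.

**Lemma 7.** There are linear functionals $\mu_y$ on $\mathbb R^\Omega$, for $y\in Y$, such that:

(a) $|\mu_y(h)-h(\mathbf 1)|\le4K^2\|h\|_y$ for all $h$;

(b) $|\mu_y(h)-\mu_{y'}(h)|\le2(K\ell+\varepsilon_y+\varepsilon_{y'})\max\{\|h\|_y,\|h\|_{y'}\}$ for all $h$ and all $y\sim y'$;

(c) $|\mathbb E_y\,\mu_y(A_y)|\le\frac14+CK\ell\Lambda/m$.

*Proof.* The functional $f\mapsto Tf(y,\omega)$ has norm $\varepsilon(y,\omega)$ on the kernel of the surjection $\mathcal L_y\to\mathbb R^\Omega$, $f\mapsto f(y,\cdot)$. Extend it from that kernel to $\mathcal L_y$ with the same norm, and subtract this extension from the original functional. The difference factors through $\mathbb R^\Omega$. We obtain a functional $\nu_{y,\omega}$ on $\mathbb R^\Omega$ with
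$$
|Tf(y,\omega)-\nu_{y,\omega}(f(y,\cdot))|\le\varepsilon(y,\omega)\,\mathrm{Lip}(f)\qquad(f\in\mathcal L_y).\tag{4}
$$
Put $h^\omega(z)=h(\omega z)$ and define $\mu_y(h)=\mathbb E_\omega\,\nu_{y,\omega}(h^\omega)$.

(a) Set $f=h^\omega$ over $y$, and $f=0$ over all $x$ with $d_Y(x,y)\ge g$. These two sets are at distance $R$, so $f$ is $\|h\|_y$-Lipschitz. Extend $f$ to $G$ by McShane's theorem. Then $f\in\mathcal L_y$ and $f(y,\omega)=h(\mathbf 1)$. Now apply (T3), (4) and $\varepsilon(y,\omega)\le2K^2$, and average over $\omega$.

(b) Set $f=h^\omega$ over both $y$ and $y'$, and $f=0$ over all $x$ with $d_Y(x,y)\ge g$. Both fibres are at distance at least $R/2$ from the latter set. Moreover,
$$
d((y,z),(y,z'))\le d((y,z),(y',z'))+\ell\le2\,d((y,z),(y',z')).
$$
So $f$ has Lipschitz constant at most $2\max\{\|h\|_y,\|h\|_{y'}\}$. Its McShane extension lies in $\mathcal L_y\cap\mathcal L_{y'}$. Apply (4) at $(y,\omega)$ and at $(y',\omega)$, use (T1), and average over $\omega$.

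(c) Fix $y$, and define
$$
f_i(x,z)=\Big(1-\frac{d_Y(x,y)}g\Big)_+z_i,\qquad f_\omega=\frac1m\sum_i a(\lambda_i(y))\,\omega_if_i .
$$
Then $f_\omega\in\mathcal L_y$ and $f_\omega(y,\cdot)=A_y^\omega$. The function $f_\omega$ is bounded by $\|a\|_\infty$. It changes by at most $2\|a\|_\infty/m$ along a switch and by at most $\|a\|_\infty\ell/R$ along a move. Since $R\ge m$, we get $\mathrm{Lip}(f_\omega)\le C\Lambda/m$.

If $a(\lambda_i(y))\ne0$, then flipping $\omega_i$ over $y$ is a switch. Hence (T2) gives
$$|\mathbb E_\omega\,\omega_i\,Tf_i(y,\omega)|\le\tfrac12\mathrm{Lip}(Tf_i)\le\tfrac14 .$$
Together with (4), this yields $|\mu_y(A_y)|\le\frac14A_y(\mathbf 1)+C\varepsilon_y\Lambda/m$. Average over $y$ and use (2). ∎

## 6. Proof of Theorem 1

We keep the assumption $\mathrm{ae}(|G|)<K\le m$ and compare
$$
\alpha=\mathbb E_y\,\mu_y(A_y)\qquad\text{and}\qquad\beta=\mathbb E_y\,\mu_y(B_y).
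$$
By Lemma 7(a),
$$
|\mu_y(h)|\le9m^2\|h\|_\infty\qquad\text{for all }y\text{ and }h.\tag{5}
$$
All our test functions are bounded by $C\Lambda^2$. So by Lemma 4, the bad vertices, and the edges with a bad endpoint, contribute $O(\Lambda^2/m)=o(1)$ to each average below.

By (2), Lemma 7(a) and Lemma 5,
$$
\beta\ge1-\frac{CK^2\Lambda^3}{m\ell}-o(1).\tag{6}
$$
By (G1) and (5), followed by the antisymmetry in (2),
$$
\alpha-\beta=\mathbb E_{y\sim y'}\,\mu_y(h_{yy'})+o(1)
=\tfrac12\,\mathbb E_{y\sim y'}\,(\mu_y-\mu_{y'})(h_{yy'})+o(1),
$$
where the averages are over directed edges. When both endpoints are good, Lemma 5 bounds both $\|h_{yy'}\|_y$ and $\|h_{yy'}\|_{y'}=\|h_{y'y}\|_{y'}$. Lemma 7(b) and $\mathbb E_y\varepsilon_y\le4K\ell$ therefore give
$$
|\alpha-\beta|\le\frac{CK\ell\Lambda^2}{(m^2\ell)^{1/3}}+o(1).\tag{7}
$$
Combining (6), (7) and Lemma 7(c), we find that for large $m$
$$
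\frac12\le C\Big(\frac{K^2\Lambda^3}{m\ell}+K\Lambda^2\Big(\frac\ell m\Big)^{2/3}+\frac{K\ell\Lambda}{m}\Big).
$$
Put $\kappa=K\Lambda^2m^{-4/7}$. Since $\ell=m^{1/7}$, the right side is at most $C(\kappa^2+\kappa)$. Hence $\kappa\ge c$.

This holds for every $K$ with $\mathrm{ae}(|G|)<K\le m$. If there is no such $K$, then $\mathrm{ae}(|G|)\ge m$. In both cases
$$
\mathrm{ae}(|G|)\ge c\,m^{4/7}/\Lambda^2 .
$$
Given a large $n$, by (3) we can choose $J$ so that $|G|\le n$ and $m\asymp\log n/\log\log n$. Then $\Lambda\asymp\log\log n$, and the theorem follows because $\mathrm{ae}$ is nondecreasing. ∎

## 7. Proof of Theorem 2

The lower bound is the result of [JL] quoted in the introduction; see also [NR, §1.3]. We prove the upper bound.

Let $X\subset M$ with $|X|\le n$, and let $\phi$ be a $1$-Lipschitz map from $X$ to a Hilbert space. We may take the target to be $\mathbb R^k$ with its Euclidean norm $|\cdot|$. The map $v\mapsto(d(v,x))_{x\in X}$ from $M$ to $\ell_\infty^X$ is $1$-Lipschitz and is isometric on $X$. So we may also assume that $M$ is a finite-dimensional normed space.

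**A family of approximations.** Let $\gamma$ be a standard Gaussian vector in $\mathbb R^k$. For $v\in M$ and $t>0$, put
$$
Z_t(v)=\sum_{x\in X}\exp\big(\sqrt t\,\gamma\cdot\phi(x)-3t\|v-x\|^2\big).
$$
Let $\langle\cdot\rangle$ denote the average over $x\in X$ with weights proportional to these summands. Define
$$
F_t(v)=\mathbb E\langle\phi(x)\rangle,\qquad q_t(v)=t\,\mathbb E\langle\|v-x\|^2\rangle .
$$
Let $r=r(v)=\mathrm{dist}(v,X)$, and let $x_v\in X$ be a nearest point to $v$. Then $|\phi(x)-\phi(x_v)|\le2\|v-x\|$ for all $x\in X$. By Cauchy–Schwarz,
$$
|F_t(v)-\phi(x_v)|\le2\sqrt{q_t(v)/t}.\tag{8}
$$

Gaussian integration by parts gives $F_t=t^{-1/2}\,\mathbb E[\gamma\log Z_t]$. Let $v$ be a point at which $r$ and all the functions $\|\cdot-x\|$ are differentiable, as is true almost everywhere. For a unit vector $\xi\in M$ we have $|\partial_\xi\log Z_t|\le6t\langle\|v-x\|\rangle$. Bessel's inequality gives $|\mathbb E[\gamma V]|^2\le\mathbb EV^2$ for every scalar random variable $V$. Therefore
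$$
|\partial_\xi F_t(v)|\le6\sqrt{q_t(v)}.\tag{9}
$$

**Summing over scales.** A second integration by parts gives
$$
\frac{d}{dt}\,\mathbb E\log Z_t=\frac12\,\mathbb E\big\langle|\phi(x)-\langle\phi\rangle|^2\big\rangle-3\,\mathbb E\langle\|v-x\|^2\rangle\le-\frac{q_t}{t}.
$$
Here we bounded the variance by $\langle|\phi(x)-\phi(x_v)|^2\rangle\le4\langle\|v-x\|^2\rangle$.

As $t\to0$, $\mathbb E\log Z_t$ tends to $\log|X|$. Keeping only the summand $x=x_v$ shows that $\mathbb E\log Z_t\ge-3tr^2$. So for $v\notin X$,
$$
\int_0^{(\log n)/r^2}q_t(v)\,\frac{dt}{t}\le4\log n .
$$
Put $s=\log\log n$. The interval $[1/r^2,(\log n)/r^2]$ has $dt/t$-measure $s$, so Cauchy–Schwarz gives
$$
\frac1s\int_{1/r^2}^{(\log n)/r^2}\sqrt{q_t(v)}\,\frac{dt}t\le L,\qquad\text{where } L=2\sqrt{\frac{\log n}{s}} .\tag{10}
$$

**The extension.** Fix a smooth probability density $\eta$ on $\mathbb R$ supported in $[0,1]$. Define $F=\phi$ on $X$, and
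$$
F(v)=\frac1s\int_0^\infty\eta\Big(\frac{\log(t\,r(v)^2)}{s}\Big)F_t(v)\,\frac{dt}{t}\qquad(v\notin X).
$$
This is a probability average over the interval in (10), on which $t^{-1/2}\le r$. By (8) and (10), $|F(v)-\phi(x_v)|\le CL\,r(v)$. Hence $F$ is continuous at the points of $X$.

Off $X$, the map $F$ is locally Lipschitz, and almost everywhere
$$
\partial_\xi F=\frac1s\int\eta\Big(\frac{\log(tr^2)}s\Big)\partial_\xi F_t\,\frac{dt}t+\frac{2\,\partial_\xi r}{s^2r}\int\eta'\Big(\frac{\log(tr^2)}s\Big)\big(F_t-\phi(x_v)\big)\frac{dt}t .
$$
We could subtract $\phi(x_v)$ in the last integral because $\int\eta'=0$. By (9) and (10), the first term has norm at most $CL$. By (8), (10) and $|\partial_\xi r|\le1$, the second has norm at most $CL/s$.

Thus $F$ is locally $CL$-Lipschitz off the finite set $X$, and it is continuous on $M$. Restricting to line segments shows that $F$ is $CL$-Lipschitz on $M$. ∎

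## References

[C] T. K. Carne, A transmutation formula for Markov chains, *Bull. Sci. Math.* 109 (1985).

[CKR] G. Calinescu, H. Karloff, Y. Rabani, Approximation algorithms for the 0-extension problem, *SIAM J. Comput.* 34 (2004/05).

[E] P. Enflo, A counterexample to the approximation problem in Banach spaces, *Acta Math.* 130 (1973).

[ES] P. Erdős, H. Sachs, Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl, *Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe* 12 (1963).

[F] M. Fernández-Unzueta, Lipschitz $p$-summing multilinear operators correspond to Lipschitz $p$-summing operators, arXiv preprint (2022).

[FJ] J. D. Farmer, W. B. Johnson, Lipschitz $p$-summing operators, *Proc. Amer. Math. Soc.* 137 (2009).

[GSV] D. Guo, S. Shamai, S. Verdú, Mutual information and minimum mean-square error in Gaussian channels, *IEEE Trans. Inform. Theory* 51 (2005).

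[JL] W. B. Johnson, J. Lindenstrauss, Extensions of Lipschitz mappings into a Hilbert space, *Contemp. Math.* 26 (1984).

[JLS] W. B. Johnson, J. Lindenstrauss, G. Schechtman, Extensions of Lipschitz maps into Banach spaces, *Israel J. Math.* 54 (1986).

[LN] J. R. Lee, A. Naor, Extending Lipschitz functions via random metric partitions, *Invent. Math.* 160 (2005).

[MP] M. B. Marcus, G. Pisier, Characterizations of almost surely continuous $p$-stable random Fourier series and strongly stationary processes, *Acta Math.* 152 (1984).

[NR] A. Naor, Y. Rabani, On Lipschitz extension from finite subsets, *Israel J. Math.* 219 (2017); arXiv:1506.04398.

[PT] D. M. Pellegrino, E. V. Teixeira, Three problems of Farmer and Johnson on Lipschitz summability, arXiv:2611.36010 (2026).

[ST] R. Schwartz, N. Tur, The metric relaxation for 0-extension admits an $\Omega(\log^{2/3}k)$ gap, *Proc. STOC* (2021).
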